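\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathsf M}
\newcommand{\m}{\mathsf m}
\newcommand{\dd}{\mathsf d}
\newcommand{\bM}{\overline{\mathsf M}}
\newcommand{\om}{\overline{\mathsf m}}
\newcommand{\od}{\overline{\mathsf d}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\BG}{\mathsf{BG}}
\newcommand{\BM}{\mathsf{BM}}
\newcommand{\Ray}{\mathsf{Ray}}
\newcommand{\diam}{\mathsf{diam}}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}

\begin{document}

\title{Ricci Bounds for Cones over Arbitrary Metric Measure Spaces}
\author{Claude}
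\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Bacher and Sturm that a metric measure space satisfies $\CD(N-1,N)$ and has diameter at most $\pi$ if and only if its $N$-Euclidean cone satisfies $\CD(0,N+1)$. The corresponding equivalence holds for spherical and hyperbolic cones. The results cover every real $N\ge1$, and they require neither infinitesimal Hilbertianity nor any non-branching hypothesis.

The proof also shows that, for all $K\in\R$ and $N>1$, the reduced condition $\CD^*(K,N)$ is equivalent to $\CD(K,N)$ on every metric measure space.
\end{abstract}

\section{Introduction}

The curvature-dimension condition $\CD(K,N)$ of Sturm \cite{St} and Lott \& Villani \cite{LV} uses optimal transport to express that a metric measure space has Ricci curvature at least $K$ and dimension at most $N$. It holds for Riemannian and Finsler manifolds with these bounds and for their limits. It also admits spaces with heavily branching geodesics and non-constant dimension \cite{Ma}, to which most of the finer theory does not apply. In this paper we determine exactly when a cone satisfies the condition, without excluding any of these spaces.

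\subsection{Statement of the Main Results}

The \emph{$N$-Euclidean cone} over $(\M,\dd,\m)$ is $\M\times[0,\infty)$ with $\M\times\{0\}$ collapsed to a point. It carries the measure $d\m(x)\otimes r^Ndr$, and the distance between $(x,r)$ and $(y,s)$ is $\sqrt{r^2+s^2-2rs\cos(\dd(x,y)\wedge\pi)}$.

\begin{theorem}\label{main0}
Let $N\in[1,\infty)$. A metric measure space $(\M,\dd,\m)$ satisfies $\CD(N-1,N)$ and $\diam(\M)\le\pi$ if and only if its $N$-Euclidean cone satisfies $\CD(0,N+1)$.
\end{theorem}

This is Conjecture 2.2 of Bacher and Sturm \cite{BS14}, who proved it for weighted Riemannian manifolds. Ohta \cite{Oh} had shown that the weaker measure contraction property $\mathsf{MCP}$ passes to Euclidean cones. Ketterer treated warped products with Finsler fibers \cite{K13} and then proved the equivalence for infinitesimally Hilbertian spaces, that is, for the $\mathsf{RCD}$ condition \cite{K15,K25}. The closest work beyond that class is by Calisti, Ketterer and S\"amann \cite{CKS}. Under essential non-branching hypotheses they show that $\CD$ for the cone implies $\CD$ for $\M$, and that $\CD$ for $\M$ implies $\mathsf{MCP}$ for the cone. They conjecture that the latter conclusion can be improved to $\CD$; see also \cite[Conjecture 2.25]{K25b}.

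Theorem \ref{main0} is the case $\kappa=0$ of a result on the $(\kappa,N)$-cones of Definition \ref{defcone}. The cases $\kappa=1$ and $\kappa=-1$ are the spherical and the hyperbolic cone.

\begin{theorem}\label{main}
For every metric measure space $(\M,\dd,\m)$, every $\kappa\in\R$ and every $N\in[1,\infty)$ the following are equivalent:
\begin{itemize}
\item[(i)] $(\M,\dd,\m)$ satisfies $\CD(N-1,N)$ and $\diam(\M)\le\pi$.
\item[(ii)] The $(\kappa,N)$-cone over $(\M,\dd,\m)$ satisfies $\CD(\kappa N,N+1)$.
\end{itemize}
\end{theorem}

The conjectures in \cite{CKS,K25b} also allow other warping functions, which we do not treat. Our second main result concerns the reduced curvature-dimension condition of \cite{BS10}.

\begin{theorem}\label{reduced}
Let $K\in\R$ and $N\in(1,\infty)$. A metric measure space satisfies $\CD^*(K,N)$ if and only if it satisfies $\CD(K,N)$.
\end{theorem}

For essentially non-branching spaces this is due to Cavalletti and Milman \cite{CM}, and to Li \cite{Li} when the measure is infinite. Their theorem also covers the local version of the condition. That part fails in branching spaces, by an example of Rajala \cite{R16}.

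\medskip

The proofs pass through a \emph{ray condition}, which is a Brunn--Minkowski inequality between level sets of $1$-Lipschitz functions. It replaces the needle decomposition \cite{CMo} and the condition $\CD^1$ of \cite{CM}. Section \ref{net} develops the tools that handle branching. Section \ref{rays} relates the ray condition to $\CD$ and $\CD^*$, and Section \ref{cones} carries it between a space and its cones.

Several ideas are borrowed. Slicing a transport by signed distances from level sets of a potential, and the role of the second time derivative of that potential, come from \cite{Ca,CM}. Gaining a dimension by varying the thickness of slabs goes back to \cite{CS,CMo}. The passage from the cone to $\M$ follows the two-dimensional localization of \cite{CKS}. Successive replacement of intermediate measures in branching spaces is due to Rajala \cite{R12}. For essentially non-branching spaces, $\CD$ was deduced from a strong Brunn--Minkowski inequality in \cite{MPR}.

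\subsection{Basic Definitions and Notations}

As in \cite{BS14}, a \emph{metric measure space} is a complete separable metric space with more than one point, together with a locally finite Borel measure of full support. Geodesics are minimizing and have constant speed. The total mass of a measure $q$ is $|q|$.

Let $\sn_k$ solve $y''+ky=0$ with $y(0)=0$, $y'(0)=1$. Put $\cs_k=\sn_k'$ and $\ct_k=\cs_k/\sn_k$. Let $D_k=\pi/\sqrt k$ for $k>0$ and $D_k=\infty$ otherwise. A \emph{triple} is a vector $\bs=(s_0,s_1,s_2)$ with $s_0<s_1<s_2$. If $s_2-s_0<D_k$, we put
$$\sigma_0=\frac{\sn_k(s_2-s_1)}{\sn_k(s_2-s_0)},\quad \sigma_2=\frac{\sn_k(s_1-s_0)}{\sn_k(s_2-s_0)},\quad
w^{k,n}_\bs(a,b)=\big(\sigma_0a^{1/n}+\sigma_2b^{1/n}\big)^n$$
for $n>0$, and $w^{k,0}_\bs(a,b)=\max(a,b)$. Every solution of $y''+ky=0$ satisfies $y(s_1)=\sigma_0y(s_0)+\sigma_2y(s_2)$. The function $w^{k,n}_\bs$ is concave if $n\ge1$. For $N=n+1$ and $c_0,c_2>0$, H\"older's inequality reads
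\begin{equation}\label{holder}
(c_0+c_2)\,w^{k,n}_\bs(a,b)\ \ge\ \big[(c_0\sigma_0^na)^{1/N}+(c_2\sigma_2^nb)^{1/N}\big]^N .
\end{equation}
Equality holds for a suitable ratio $c_2/c_0$ (in the limit, if $n=0$).

We use two classical facts.

\begin{lemma}\label{tools}
\begin{itemize}
\item[(i)] Let $\mu,\mu'$ be finite measures on compact metric spaces $A,B$, and let $\Gamma\subset A\times B$ be closed. Suppose $\mu(C)\le\mu'(\Gamma(C))$ for all compact $C\subset A$, where $\Gamma(C)$ is the image of $C$ under the relation $\Gamma$. Then some measure on $\Gamma$ has first marginal $\mu$ and second marginal at most $\mu'$.
\item[(ii)] Let $F$ be continuous on an open interval, and let $E$ be the set of $\xi$ where $F(\xi+\epsilon)=F(\xi)+p(\xi)\epsilon+O(\epsilon^2)$. Then $E$ is a countable union of compact sets on which $F$ and $p$ are Lipschitz. At almost every point of $E$, the function $F$ has a second order Taylor expansion, and its second derivative $F''$ in this sense is the approximate derivative of $p$.
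\end{itemize}
\end{lemma}

Assertion (i) is Strassen's theorem \cite{Str}, applied after adding to $A$ a point of mass $|\mu'|-|\mu|$ related to all of $B$. Assertion (ii) is due to Marcinkiewicz and Zygmund \cite[Ch.~XI, \S4]{Zy}. It allows us to apply the area formula on $E$ to any smooth function of $(\xi,F,p)$.

\subsection{The Curvature-Dimension Condition}

Let $\sigma^{(t)}_{K,N}(\theta)=\sn_{K/N}(t\theta)/\sn_{K/N}(\theta)$, read as $t$ for $\theta=0$ and as $\infty$ for $\theta\ge D_{K/N}$. Put $\tau^{(t)}_{K,N}=t^{1/N}(\sigma^{(t)}_{K,N-1})^{1-1/N}$ for $N>1$, and $\tau^{(t)}_{0,1}=t$.

\begin{definition}[\cite{St,BS10}]
A metric measure space satisfies $\CD(K,N)$ if any two probability measures $\rho_0\m$, $\rho_1\m$ with finite second moments admit an optimal coupling $q$ and an $L^2$-Wasserstein geodesic $(\rho_t\m)_{t\in[0,1]}$ with
\begin{equation}\label{cd}
\int\rho_t^{1-\frac1{N'}}d\m\ge\int\Big[\tau^{(1-t)}_{K,N'}(\dd(x,y))\rho_0(x)^{-\frac1{N'}}+\tau^{(t)}_{K,N'}(\dd(x,y))\rho_1(y)^{-\frac1{N'}}\Big]dq
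\end{equation}
for all $t\in(0,1)$ and $N'\ge N$. The condition $\CD^*(K,N)$ asks the same for boundedly supported measures, with $\sigma$ in place of $\tau$.
\end{definition}

The condition $\CD(K,N)$ implies $\CD^*(K,N)$. Both imply that the space is proper, geodesic and of Hausdorff dimension at most $N$ \cite{St,BS10}.

Given a point $y$ and a compact set $A$, let $\widehat A$ be the union of all geodesics from $y$ to points of $A$, and let $A^t$ be the set of their $t$-intermediate points. We call $A$ \emph{star-shaped} about $y$ if $\widehat A=A$. In a proper geodesic space, $\widehat A$ is compact and star-shaped.

\begin{definition}
A proper geodesic metric measure space satisfies $\BG(k,n)$, $n\ge0$, if its diameter is at most $D_k$ and, for every $y$ and every compact $S$ star-shaped about $y$,
$$\dd(y,\cdot)_*(\m|_S)=g(s)\sn_k^n(s)\,ds\quad\text{with $g$ nonincreasing on $(0,D_k)$.}$$
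A \emph{Bishop--Gromov space} is one that satisfies $\BG(k,n)$ for some $k$ and $n$.
\end{definition}

\begin{lemma}\label{bg}
\begin{itemize}
\item[(i)] $\CD(kn,n+1)$ and $\diam(\M)\le D_k$ imply $\BG(k,n)$. The condition $\CD^*(K,N)$ implies $\BG(-|K|/N,N)$.
\end{itemize}
If $\BG(k,n)$ holds, then so do the following assertions.
\begin{itemize}
\item[(ii)] Write $\m=\int\m_s\,ds$ with $\m_s$ concentrated on $\{\dd(y,\cdot)=s\}$. For all $s<s'$ in a set of full measure in $(0,D_k)$ and all compact $A$,
$$\m_s(\widehat A)/\sn_k^n(s)\ge\m_{s'}(A)/\sn_k^n(s').$$
\item[(iii)] Let $A,B$ be compact with $\diam(A\cup B)\le R$. Let $\varphi,\psi$ be continuous with $\psi(y)-\varphi(x)\le\dd^2(x,y)/2$ on $A\times B$, and suppose that each $x\in A$ gives equality for some $y\in B$. Then the $t$-intermediate points of the pairs with equality form a set of measure at least $c_R(t)\,\m(A)$. Here $c_R(t)>0$, and $c_R(t)\to1$ as $t\to0$.
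\item[(iv)] Let $u$ be $1$-Lipschitz, and let $E$ be the set of $x$ with $u(y)-u(x)=\dd(x,y)>0$ for some $y$. Then $u_*(\m|_E)$ vanishes on Lebesgue null sets.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply \eqref{cd} and Jensen's inequality to the uniform distributions on $A$ and on balls shrinking to $y$. This gives
\begin{equation}\label{mcp}
\m(A^t)\ge\m(A)\inf_{x\in A}\ t\Big(\frac{\sn_k(t\,\dd(y,x))}{\sn_k(\dd(y,x))}\Big)^n .
\end{equation}
Under $\CD^*(K,N)$ the same holds with $k=-|K|/N$ and $n=N$. Spheres are null sets, since otherwise all smaller concentric spheres would have positive measure. Hence points are null too. Let $G=\dd(y,\cdot)_*(\m|_S)/\sn_k^n$. Applying \eqref{mcp} to thin shells of $S$ gives $G(tI)\ge tG(I)$ for all intervals $I$ and all $t\in(0,1)$. Thus $G$ has a nonincreasing density.

(ii) For a fixed $A$ this follows from the definition with $S=\widehat A$. Every compact set is a decreasing intersection of members of one countable family of compact sets, and $A\mapsto\widehat A$ commutes with such intersections.

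(iii) For $B=\{y\}$, apply (ii) to $A\cap\{\dd(y,\cdot)=s'\}$ with $s=(1-t)s'$ and integrate. This gives the claim with $c_R(t)=\inf_{s'\le R}(1-t)(\sn_k((1-t)s')/\sn_k(s'))^n$, the infimum being taken within $(0,D_k)$.

In general we argue as in \cite{CH}. Take an $\epsilon$-dense set $y_1,\dots,y_l$ in $B$. Choose $\psi_i$ within $\epsilon$ of $\psi(y_i)$ so that the functions $\dd^2(\cdot,y_i)/2-\psi_i$ are pairwise different almost everywhere on $A$. Let $A_i\subset A$ be the set where the $i$-th function is strictly smallest. If $(x,y_i)$ and $(x',y_j)$ have a common $t$-intermediate point, then
$$\dd^2(x,y_j)+\dd^2(x',y_i)\le\dd^2(x,y_i)+\dd^2(x',y_j).$$
This is impossible for $x\in A_i$, $x'\in A_j$ and $i\ne j$. So the contractions of the sets $A_i$ towards the points $y_i$ are disjoint, and their union has measure at least $c_R(t)\m(A)$. For small $\epsilon$, this union lies in any given neighborhood of the compact set in the assertion.

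(iv) It suffices to consider a compact $A$ such that $u(A)$ is null and each $x\in A$ has a $y$ with $u(y)-u(x)=\dd(x,y)=\delta$, for a fixed $\delta>0$. By (iii) with $\varphi=\delta u$ and $\psi=\delta u-\delta^2/2$, the set $u^{-1}(u(A)+t\delta)$ has measure at least $c_R(t)\m(A)$. By Fubini's theorem it is null for almost every $t$.
\end{proof}

\section{Brunn--Minkowski Inequalities on Networks}\label{net}

When geodesics branch, mass cannot be followed along individual curves. One can still switch from one transport geodesic to another wherever the two meet. The following definition retains only this feature.

\begin{definition}
A \emph{network} consists of Borel subsets $X_0,X_1,X_2$ of Polish spaces (its layers), $\sigma$-finite measures $m_i$ on $X_i$, and Borel relations $\to$ from $X_0$ to $X_1$ and from $X_1$ to $X_2$.
\begin{itemize}
\item[$\diamond$] If $x\to z\to y$, then $(x,z,y)$ is a \emph{chain} and $x,y$ are \emph{linked}. The middle points of the chains from $A\subset X_0$ to $B\subset X_2$ form the set $Z(A,B)$.
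\item[$\diamond$] The network is \emph{proper} if, for compact $A$ and $B$, these chains form a compact set and $m_1(Z(A,B))<\infty$.
\item[$\diamond$] A \emph{label} is a Borel map on $X_0\sqcup X_1\sqcup X_2$ that is constant on each chain.
\item[$\diamond$] A \emph{plan} is a finite measure $q$ on the quadruples $(x,y,a,b)$ with $x,y$ linked and $a,b>0$, such that $x_*(aq)\le m_0$ and $y_*(bq)\le m_2$. We call $a$ and $b$ the \emph{marks}.
\end{itemize}
Let $w\ge0$ be a Borel function of the marks and possibly of a label. The network satisfies $\BM(w)$ if
\begin{equation}\label{bm}
m_1(Z(A,B))\ge\int_{A\times B}w(a,b)\,dq
\end{equation}
for all plans $q$ and all Borel sets $A,B$. It satisfies $\BM_0(w)$ if this holds for all plans with constant marks.
\end{definition}

A mark should be thought of as volume per unit mass. The set $Z(A,B)$ is analytic, hence measurable. By inner regularity, it suffices to check \eqref{bm} for compact $A$ and $B$.

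\begin{lemma}\label{fibers}
\begin{itemize}
\item[(i)] Let $c_0,c_1,c_2$ be positive real labels. If $\BM(w)$ holds for the measures $m_i$, then $\BM(\tilde w)$ holds for the measures $c_im_i$, where $\tilde w(a,b)=c_1w(a/c_0,b/c_2)$.
\item[(ii)] Let $\Lambda$ be a label with values in $\R^d$, and let $m_i=\int m_i^p\,dp$ with $m_i^p$ concentrated on $\{\Lambda=p\}$. If almost every \emph{fiber} $(m_0^p,m_1^p,m_2^p)$ satisfies $\BM(w)$, then so does the network. If the network is proper, then the converse holds, and the set of $p$ for which $\BM(w)$ fails is always Lebesgue measurable. The same is true for \eqref{bm} restricted to one pair of constant marks.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Divide the marks by $c_0$ and $c_2$, apply \eqref{bm} to $A\cap\{c_1>h\}$ and $B$, and integrate over $h>0$.

(ii) A plan disintegrates as $q=\int q^pdp$, and almost every $q^p$ is a plan of its fiber. Integrating \eqref{bm} proves the first claim.

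Now let the network be proper. Exhaust $X_0$ and $X_2$, up to null sets, by compact sets. Since $Z$ commutes with decreasing intersections of compact sets, one countable family of compact pairs $(A,B)$ suffices to test almost every fiber. For such a pair, consider the $(p,q)$ for which $q$ is a plan of the fiber $p$, concentrated on $A\times B$, that violates \eqref{bm}. They form a Borel set, whose projection to $\R^d$ is analytic. If this projection is not null, choose $q^p$ by the Jankov--von Neumann selection theorem. Integrate over a bounded Borel set $E$ of positive measure on which $|q^p|$ is bounded. The resulting plan violates \eqref{bm} for $A\cap\Lambda^{-1}(E)$ and $B$.
\end{proof}

The next lemma passes from constant to variable marks. Its proof uses a measure-theoretic form of the principal partition from combinatorial optimization, cf.\ \cite{Fu}.

\begin{lemma}\label{marks}
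Let $w=w^{k,n}_\bs$ with $n\ge1$. On a proper network, $\BM_0(w)$ implies $\BM(w)$.
\end{lemma}

\begin{proof}
We may assume that $q$ is concentrated on a compact product $A\times B$ and that its marks are bounded away from $0$ and $\infty$. We may also replace $m_0,m_2$ by the smaller measures $x_*(aq)$, $y_*(bq)$.

Call a pair of Borel sets $S\subset A$, $T\subset B$ \emph{saturated} if $T$ contains the set $\Gamma(S)$ of points of $B$ linked to $S$. Saturated pairs are stable under countable unions and intersections. The functional
$$F_\lambda(S,T)=\lambda m_0(S)-m_2(T)$$
is a finite signed measure on $A\sqcup B$. It attains its supremum over saturated pairs: if $P_i$ is within $2^{-i}$ of the supremum, then $\limsup P_i$ is a maximizer. If $\lambda<\lambda'$ and $P,P'$ maximize $F_\lambda,F_{\lambda'}$, then $P\cup P'$ maximizes $F_{\lambda'}$, because
$$F_{\lambda'}(P\setminus P')\ge F_\lambda(P\setminus P')=F_\lambda(P)-F_\lambda(P\cap P')\ge0 .$$

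Choose $\lambda_j=(1+\epsilon)^j\lambda_0$, $0\le j\le L$, with $\lambda_0\le b/a\le\lambda_L$ $q$-almost everywhere. The plan $q$ shows that $(\emptyset,\emptyset)$ maximizes $F_{\lambda_0}$ and that $(A,B)$ maximizes $F_{\lambda_L}$. So there are maximizers $(S_j,T_j)$ of $F_{\lambda_j}$ increasing from the former pair to the latter. Put $A_j=S_j\setminus S_{j-1}$ and $B_j=T_j\setminus T_{j-1}$. A point of $A_i$ can be linked to a point of $B_j$ only if $j\le i$. Hence the sets $Z(A_j,B_j)$ are pairwise disjoint.

Maximality of $(S_j,T_j)$ gives $m_2(B_j)\le\lambda_jm_0(A_j)$. Comparing $(S_{j-1},T_{j-1})$ with $(S_{j-1}\cup C,T_{j-1}\cup\Gamma(C))$ gives $\lambda_{j-1}m_0(C)\le m_2(\Gamma(C)\cap B_j)$ for compact $C\subset A_j$. By Lemma \ref{tools}(i) there is a plan on $A_j\times B_j$ of mass $m_0(A_j)$ with marks $(1,\lambda_{j-1})$. Therefore
$$m_1(Z(A,B))\ge\sum_jw(1,\lambda_{j-1})\,m_0(A_j)\ge\frac1{1+\epsilon}\sum_jw(1,\lambda_j)\,m_0(A_j).$$
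Let $(f_j,g_j)=\nabla w(1,\lambda_j)$. Since $w$ is concave and homogeneous of degree one, $g_j$ is nonincreasing in $j$, and $w(a,b)\le f_ia+g_ib\le f_ia+g_jb$ for $j\le i$. Thus
$$\int w\,dq\le\sum_j\big[f_jm_0(A_j)+g_jm_2(B_j)\big]\le\sum_jw(1,\lambda_j)\,m_0(A_j).$$
Let $\epsilon\to0$.
\end{proof}

The inequality for sets yields intermediate measures with controlled density, provided that we allow the coupling to change.

\begin{lemma}\label{route}
Let a proper network satisfy $\BM(w)$, with $w$ continuous as a function of $(x,y,a,b)$. Let $q$ be a plan concentrated on a compact product $A\times B$, with marks bounded away from $0$ and $\infty$. Then there is a measure $\nu$ on marked chains $(x,z,y,a,b)$ such that $(x,a)$ and $(y,b)$ each have the same distribution as under $q$, and
$$z_*(w\,\nu)\le m_1 .$$
If $q$ has constant marks, then $\BM_0(w)$ suffices.
\end{lemma}

\begin{proof}
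The measures on marked chains with the two prescribed distributions form a nonempty compact convex set $\mathcal V$, and each of them induces a plan. By the minimax theorem it suffices to find, for each continuous $h\ge0$ on $Z=Z(A,B)$, some $\nu\in\mathcal V$ with $\int h(z)w\,d\nu\le\int_Zh\,dm_1$.

Let $\nu$ minimize the \emph{unweighted} integral $\int h(z)\,d\nu$ over $\mathcal V$. This is a transport problem for the lower semicontinuous cost $\min\{h(z):x\to z\to y\}$, where $\min\emptyset=\infty$. Kantorovich duality \cite[Theorem 5.10]{Vi} provides continuous functions $f$ on $A$ and $g$ on $B$ with $f(x)+g(y)\le h(z)$ on all chains and $\int(h-f-g)\,d\nu\le\epsilon$. Put $A_\xi=\{f\ge\xi\}$ and $B_\xi=\{g\ge-\xi\}$. If $z\in Z(A_\xi,B_\xi)$, then
$$-\max_{z\to y}g(y)\le\xi\le\max_{x\to z}f(x).$$
This interval has length at most $h(z)$, since any $x\to z$ and any $z\to y$ form a chain. By \eqref{bm},
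$$\int(f+g)_+\,w\,d\nu=\int_\R\int_{A_\xi\times B_\xi}w\,d\nu\,d\xi\le\int_\R m_1(Z(A_\xi,B_\xi))\,d\xi\le\int_Zh\,dm_1 .$$
Hence $\int hw\,d\nu\le\int_Zh\,dm_1+\epsilon\sup w$. The measure $\nu$ does not depend on $\epsilon$, so the claim follows.
\end{proof}

\section{Rays in Metric Measure Spaces}\label{rays}

Let $u$ be a $1$-Lipschitz function on a Bishop--Gromov space. Write $x\prec y$ if $u(y)-u(x)=\dd(x,y)>0$. A unit speed geodesic between such points is a \emph{ray}. The $\sigma$-compact set $I_u$ of \emph{inner points} consists of all $z$ with $x\prec z\prec y$ for some $x,y$. By Lemma \ref{bg}(iv),
$$\m|_{I_u}=\int\m_s\,ds$$
with $\m_s$ finite on bounded sets and concentrated on $I_u\cap\{u=s\}$. For a triple $\bs$, let $\mathcal R_u(\bs)$ be the proper network with layers $I_u\cap\{u=s_i\}$, measures $\m_{s_i}$ and relation $\prec$. These networks are the fibers of a single proper network with layers $\{(x,\bs):x\in I_u,\ u(x)=s_i\}$. So Lemma \ref{fibers}(ii) justifies the uses of Fubini's theorem below.

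\begin{definition}
A Bishop--Gromov space of diameter at most $D_k$ satisfies the \emph{ray condition} $\Ray(k,n)$ if, for every $1$-Lipschitz $u$ and almost every triple $\bs$ with $s_2-s_0<D_k$, the network $\mathcal R_u(\bs)$ satisfies $\BM_0(w^{k,n}_\bs)$.
\end{definition}

For $n\ge1$ we may replace $\BM_0$ by $\BM$, by Lemma \ref{marks}.

\begin{theorem}\label{toray}
For $k\in\R$ and $n>0$, the condition $\CD^*(kn,n+1)$ implies $\Ray(k,n)$.
\end{theorem}

\begin{proof}
Put $K=kn$ and $N=n+1$. The space is a Bishop--Gromov space by Lemma \ref{bg}(i). Fix $u$.

\emph{Step 1: the inequality with an error.} Fix $\lambda>0$, $c\in\R$ and $t\in(0,1)$. Consider the triples with
$$s_2=\lambda s_0+c,\qquad s_1=(1-t)s_0+ts_2,\qquad\theta:=s_2-s_0\in(0,D_k).$$
Each $s_i$ determines $\bs$. The union of the corresponding $\mathcal R_u(\bs)$, with the measure $\m$ on each layer, is therefore a proper network with label $s_0$.

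Let $q$ be a plan of mass one on a compact product $A\times B$, with constant marks $a,b$. Its marginals have densities at most $1/a$ and $1/b$. We have $\dd(x,y)\ge|u(x)-u(y)|$, and the monotone coupling is the unique optimal one on $\R$. Hence $q$ is optimal, and every optimal coupling of its marginals is concentrated on linked pairs. The $t$-intermediate measure given by $\CD^*(K,N)$ is thus concentrated on $Z(A,B)$. By Jensen's inequality, $\m(Z(A,B))$ is at least the infimum over $A$ of
$$w(a,b)=\big[\sigma^{(1-t)}_{K,N}(\theta)a^{1/N}+\sigma^{(t)}_{K,N}(\theta)b^{1/N}\big]^N .$$
By homogeneity, and by cutting the range of the label into short intervals, $\BM_0(w)$ holds.

The fibers carry the measures $\m_{s_0}$, $(1-t+t\lambda)\m_{s_1}$ and $\lambda\m_{s_2}$. Apply Lemma \ref{fibers}(ii), and then Fubini's theorem in $(c,t)$. For almost every $\bs$, with $t=(s_1-s_0)/\theta$, every plan $q$ of $\mathcal R_u(\bs)$ on $A\times B$ with constant marks satisfies
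$$(1-t+t\lambda)\,\m_{s_1}(Z(A,B))\ge|q|\,w(a,\lambda b).$$
This holds first for rational $\lambda,a,b$, and then for all positive values by approximating the marks from below and using continuity.

Let $\eta(\theta)=\inf_t\sigma^{(t)}_{K,N}(\theta)/\tau^{(t)}_{K,N}(\theta)$. It is positive for $\theta<D_k$. Both coefficients equal $t\,[1+K\theta^2(1-t^2)/(6N)+O(\theta^4)]$ uniformly in $t$, so $\eta(\theta)\ge1-O(\theta^4)$. Choose $\lambda$ to give equality in \eqref{holder} with $c_0=1-t$ and $c_2=t\lambda$. We find that
\begin{equation}\label{err}
\mathcal R_u(\bs)\text{ satisfies }\BM_0\big(\eta(s_2-s_0)^N\,w^{k,n}_\bs\big)
\end{equation}
for almost every $\bs$.

\emph{Step 2: removing the error.} By Fubini's theorem, almost every $\bs$ has the following property. For arbitrarily small $\delta$ there is a grid $s_0=r_0<\dots<r_L=s_2$ containing $s_1$, with gaps between $\delta$ and $3\delta$, all of whose triples satisfy \eqref{err}.

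Let $q$ be a plan of $\mathcal R_u(\bs)$ on a compact product $A\times B$ with constant marks $a,b$. Call a positive vector $(Y_0,\dots,Y_L)$ with $Y_0^n=a$ and $Y_L^n=b$ \emph{feasible} if there is a measure $\nu$ on sequences $z_0\prec\dots\prec z_L$ with $u(z_i)=r_i$, whose first and last marginals are those of $q$, and with $Y_i^n\,(z_i)_*\nu\le\m_{r_i}$ for all $i$. Inserting the levels one at a time by Lemma \ref{route} produces a feasible vector. By the same lemma and gluing, feasibility is preserved when an interior entry $Y_i$ is replaced by
$$G_i(Y)=\eta(r_{i+1}-r_{i-1})^{N/n}\,(\sigma_0Y_{i-1}+\sigma_2Y_{i+1}).$$
Here the coefficients belong to $k$ and $(r_{i-1},r_i,r_{i+1})$.

Let $k'<k$, and let $\tilde Y>0$ solve $\tilde Y''+k'\tilde Y=0$ on $[s_0,s_2]$ with boundary values $a^{1/n}$ and $b^{1/n}$. The coefficients for $k$ exceed those for $k'$ by a relative amount of order $\delta^2$, whereas $\eta$ costs only $O(\delta^4)$. So for small $\delta$ there is an $\epsilon>0$ with $G_i(\tilde Y)\ge(1+\epsilon)\tilde Y(r_i)$ for all $i$. Suppose that $Y\ge c\tilde Y$ is feasible, where $0<c\le1$. Replacing each interior $Y_i$ in turn by $\max(Y_i,G_i(Y))$ gives a feasible vector that is at least $\min(1,(1+\epsilon)c)\,\tilde Y$. After finitely many rounds, $\tilde Y$ is seen to be feasible. Hence $\m_{s_1}(Z(A,B))\ge|q|\,w^{k',n}_\bs(a,b)$. Let $k'\uparrow k$.

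\emph{Step 3: the diameter.} Suppose $\diam(\M)>D_k$. Choose $y$, a small $\delta>0$ and a closed ball $C$ on which $u=\dd(y,\cdot)$ exceeds $D_k+2\delta$. By Lemmas \ref{bg}(ii) and \ref{tools}(i), for almost all $s_0\in(\delta,2\delta)$ and $s_2\in(D_k,D_k+2\delta)$ there is a plan between these levels with second marginal $\m_{s_2}|_{\widehat C}$ and constant marks $(a,1)$. Its mass and $a$ are bounded below independently of $s_0,s_2$. Fix generic $s_0,s_1$ and let $s_2\uparrow s_0+D_k$. Then $w^{k,n}_\bs(a,1)\to\infty$, so Step 2 contradicts the finiteness of $\m_{s_1}$.
\end{proof}

We shall apply the ray condition to transports with one additional real variable. This will be the time in Theorem \ref{tocd} and the radius in Theorem \ref{up}. The next lemma covers both cases.

Let $W\subset\M\times\R$ be a Borel set. We call $e=(x,\xi)\in W$ an \emph{event} with \emph{position} $x$. Suppose that we are given
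\begin{itemize}
\item[$\diamond$] a Borel relation $\prec$ on $W$, and Borel maps $T:W\to\R$ and $\Lambda:W\to\R^2$ such that $e\prec e'$ implies $T(e)<T(e')$ and $\Lambda(e)=\Lambda(e')$;
\item[$\diamond$] a number $t_*$ and real Borel functions $Q(\Lambda)$ and $\theta(\Lambda,t)$, the latter of class $C^1$ in $t\in\R$ with derivative $\dot\theta>0$;
\item[$\diamond$] a measurable family of measures $\mathsf n_t$ on the sets $W_t=\{T=t\}$.
\end{itemize}
Let $\Delta$ be the set of triples $\bt$ with $t_0<t_*<t_2$. Let $\mathcal W$ be the network with layers $\{(e,\bt):\bt\in\Delta,\ e\in W_{t_i}\}$ and measures $\int_\Delta\mathsf n_{t_i}\otimes\delta_\bt\,d\bt$, in which $(e,\bt)\to(e',\bt')$ means $e\prec e'$ and $\bt=\bt'$.

\begin{lemma}\label{slice}
Let $\M$ satisfy $\Ray(k,n)$ with $n\ge1$, and let $\mathcal W$ be proper. Assume:
\begin{itemize}
\item[(a)] For each value of $Q$ there is a $1$-Lipschitz function $u_Q$ on $\M$ such that every event with this value satisfies $x\in I_{u_Q}$ and $u_Q(x)=\theta(\Lambda,T)$.
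\item[(b)] Let $e_0,e_2$ be events with positions $x_0,x_2$, with the same $Q$, and with $T(e_0)<t_*<T(e_2)$. Then $x_0\prec z\prec x_2$ holds for $u_Q$ if and only if $z$ is the position of an event $e$ with $e_0\prec e\prec e_2$.
\item[(c)] The map $e\mapsto(x,Q)$ is injective and pulls $\m\otimes dQ$ back to $\dot\theta(\Lambda,T)\int\mathsf n_t\,dt$.
\end{itemize}
Then for almost every $\bt\in\Delta$ the network with layers $W_{t_i}$, measures $\mathsf n_{t_i}$ and relation $\prec$ satisfies $\BM(w^{k,n}_\bs)$, where $s_i=\theta(\Lambda,t_i)$.
\end{lemma}

\begin{proof}
Multiply the three measures of $\mathcal W$ by the label $\prod_{j=0}^2\dot\theta(\Lambda,t_j)$. On layer $i$, use the coordinates $(x,Q,(s_j)_{j\ne i})$. By (c), the new measure is the restriction of $\m\otimes dQ\otimes\prod_{j\ne i}ds_j$ to the image of the layer. By (a), $s_i=u_Q(x)$.

Now disintegrate with respect to the label $(Q,\bs)$. For almost every $(Q,\bs)$, the position map identifies layer $i$ of the fiber with a subset of layer $i$ of $\mathcal R_{u_Q}(\bs)$, carrying the restricted measure. By (b), it takes plans to plans and each set $Z(A,B)$ onto the corresponding set of $\mathcal R_{u_Q}(\bs)$. Chains occur only if $s_2-s_0<D_k$, since their ends are inner points. Thus almost every fiber satisfies $\BM(w^{k,n}_\bs)$. By Lemma \ref{fibers}, so does $\mathcal W$ with its original measures. Finally, apply Lemma \ref{fibers}(ii) to the label $\bt$.
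\end{proof}

\begin{theorem}\label{tocd}
For $k\in\R$ and $n\ge1$, the condition $\Ray(k,n)$ implies $\CD(kn,n+1)$.
\end{theorem}

\begin{proof}
Put $K=kn$ and $N=n+1$. Let $\bar q$ be an optimal coupling of $\rho_0\m$ and $\rho_1\m$. Let $q$ be its normalized restriction to a compact set of almost full measure on which $\rho_0(x)$ and $\rho_1(y)$ are bounded away from $0$ and $\infty$. Let $A,B$ be the supports of the marginals of $q$.

\emph{Step 1: the potential.} Since $q$ is optimal, there is a continuous function $\varphi_0$ on $A$ such that
$$\varphi_t(z)=\min_{x\in A}\Big[\varphi_0(x)+\frac{\dd^2(x,z)}{2t}\Big]$$
satisfies $\varphi_1(y)-\varphi_0(x)=\dd^2(x,y)/2$ on the support of $q$. Call a geodesic $\gamma:[0,1]\to\M$ from $A$ to $B$ \emph{calibrated} if its endpoints satisfy this identity. Every probability measure on calibrated geodesics induces an optimal coupling. For $t<t'$ we have
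\begin{equation}\label{hl}
\varphi_{t'}(z')-\varphi_t(z)\le\frac{\dd^2(z,z')}{2(t'-t)},
\end{equation}
with equality along calibrated geodesics. Write $(z,t)\prec(z',t')$ if equality holds.

Consider a path on $[0,1]$ from $A$ to $B$ that consists of finitely many geodesic pieces, each with equality in \eqref{hl}. Its action $\frac12\int|\dot\gamma|^2$ equals $\varphi_1(\gamma_1)-\varphi_0(\gamma_0)\le\dd^2(\gamma_0,\gamma_1)/2$. So it is a calibrated geodesic, and in particular it has constant speed.

The events are the pairs $e=(\gamma_t,t)$ with $\gamma$ calibrated and $T(e)=t\in(0,1)$. Fix $t_*\in(0,1)$. By the preceding remark, the speed $\ell$ of $\gamma$ and the number
$$Q=\varphi_{t_*}(\gamma_{t_*})=\varphi_t(\gamma_t)+(t_*-t)\ell^2/2$$
depend only on $e$ and are preserved by $\prec$. By compactness they are continuous. We take $\Lambda=(\ell,Q)$.

At an event $(z,t)$, \eqref{hl} traps the function $\xi\mapsto\varphi_\xi(z)$ between
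$$\varphi_1(\gamma_1)-\frac{\dd^2(z,\gamma_1)}{2(1-\xi)}\qquad\text{and}\qquad\varphi_0(\gamma_0)+\frac{\dd^2(\gamma_0,z)}{2\xi},$$
with equality at $\xi=t$. Hence $\partial_t\varphi=-\ell^2/2$, and Lemma \ref{tools}(ii) applies. At $\m\otimes dt$-almost every event with $\ell>0$ we can define $\beta=\ell^{-2}\partial_t^2\varphi$, and $-1/(1-t)\le\beta\le1/t$. Put $\beta=0$ where $\ell=0$, and let
$$\alpha=1+(t_*-t)\beta .$$
On compact subintervals of $(0,1)$, the function $\alpha$ is bounded away from $0$ and $\infty$. For $t<t_*$ we have $\alpha\ge1-t_*$.

Let $e\prec e'$ be events at times $t<t'$ with $\ell>0$ at which the values $\beta,\beta'$ are defined. Expanding \eqref{hl} to second order in the two times gives
$$\beta'\epsilon'^2-\beta\epsilon^2\le(\epsilon'-\epsilon)^2/(t'-t)\quad\text{for all }\epsilon,\epsilon'.$$
Hence $\beta\ge\beta'/(1-(t'-t)\beta')$. If $t>t_*$, apply the increasing map $b\mapsto b/(1-(t-t_*)b)$ to obtain $\beta/\alpha(e)\ge\beta'/\alpha(e')$. Since $1/\alpha=1+(t-t_*)\beta/\alpha$, this means
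\begin{equation}\label{lin}
\frac1{\alpha(e)}\ge1-h+\frac h{\alpha(e')},\qquad h=\frac{t-t_*}{t'-t_*}.
\end{equation}
For $\ell=0$ this inequality is trivial.

\emph{Step 2: slicing.} We apply Lemma \ref{slice} to the events with $\ell>0$, with $\theta=\ell(t-t_*)$ and $\mathsf n_t=\ell\alpha\m$. The network $\mathcal W$ is proper, because calibrated geodesics form a compact set and $\alpha$ is locally bounded. Let $u_Q$ be the distance from $\{\varphi_{t_*}=Q\}$, with the sign of $\varphi_{t_*}-Q$. It is $1$-Lipschitz, since $\M$ is geodesic.

If $t>t_*$ and $\varphi_{t_*}(z')\le Q$, then \eqref{hl} gives $\dd(z',\gamma_t)\ge\ell(t-t_*)$, with equality for $z'=\gamma_{t_*}$. The case $t<t_*$ is symmetric. So $u_Q(\gamma_t)=\ell(t-t_*)$. This proves (a) and the ``if'' part of (b).

Conversely, let $x_0\prec z\prec x_2$ as in (b). A ray from $x_0$ through $z$ to $x_2$ meets $\{\varphi_{t_*}=Q\}$. Traverse it with speed $\ell(e_0)$ up to that point and with speed $\ell(e_2)$ afterwards. By (a), both pieces give equality in \eqref{hl}. They therefore belong to one calibrated geodesic, and (b) follows.

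For (c), let $(z,t)$ and $(z,t')$ have the same $Q$, with speeds $\ell,\ell'$. Then $\ell(t-t_*)=u_Q(z)=\ell'(t'-t_*)$. If this number is zero, then $t=t'$. If it is, say, positive, let $\gamma$ be a calibrated geodesic through the first event. Then $\dd(\gamma_{t_*},z)=\ell'(t'-t_*)$, so $(\gamma_{t_*},t_*)\prec(z,t')$. Hence $\ell=\ell'$ and $t=t'$. At fixed $z$, the function $Q=\varphi-(t_*-t)\partial_t\varphi$ has approximate derivative $-\ell^2\alpha$ in $t$. The area formula now gives (c).

We remove the label $\ell$ from the measures by Lemma \ref{fibers}(i). For almost every $\bt\in\Delta$,
\begin{equation}\label{sl}
\text{the layers $W_{t_i}$ with the measures $\alpha\m$ satisfy }\BM(w^{k\ell^2,n}_\bt).
\end{equation}
From now on $W_t$ includes the events with $\ell=0$, so that it is compact. Assertion \eqref{sl} remains true. Indeed, for $\ell=0$ the chains have constant position, and $w^{0,n}_\bt(a,b)\le\sigma_0a+\sigma_2b$ with $\sigma_0+\sigma_2=1$.

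\emph{Step 3: a random geodesic.} Choose generic times $0<t_0<t_*<t_1<\dots<t_L<1$. Thus \eqref{sl} holds for all triples $(t_0,t_j,t_{j+1})$, and $\beta$ is defined $\m$-almost everywhere on each $W_{t_j}$.

By Lemma \ref{bg}(iii), the network with layers $A,W_{t_0},B$ and measure $\m$ on the first two satisfies $\BM(c_R(t_0)\,a)$, whatever measure is put on $B$. The symmetric statement holds for the layers $W_{t_0},W_{t_L},B$. Apply Lemma \ref{route} to the first network and then to the second. In each case, give the remaining outer layer the marginal of the current plan as its measure, and the mark $1$. Gluing the results, we obtain random elements $(x,0)\prec e_0\prec e_L\prec(y,1)$ on a probability space with law $\mathbb P$. The laws of $x$ and $y$ are the marginals of $q$, and
$$(e_0)_*(Y_0^n\,\mathbb P)\le\alpha\m,\quad(e_L)_*(Y_L^n\,\mathbb P)\le\alpha\m,\quad\text{where }Y_0^n=\frac c{\rho_0(x)},\ Y_L^n=\frac{c\,\alpha(e_L)}{\rho_1(y)}.$$
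The constant $c$ absorbs the normalization of $q$, the factors $c_R$ and the factor $1-t_*$. It can be made arbitrarily close to $1$ by choosing first $q$, and then $t_*$ near $0$ and $t_L$ near $1$.

Put $(e_0^L,Y_0^L)=(e_0,Y_0)$. For $j=L-1,\dots,1$, \emph{in this order}, apply Lemma \ref{route} to the triple $(t_0,t_j,t_{j+1})$ and the pair $(e_0^{j+1},e_{j+1})$ with marks $(Y_0^{j+1})^n$ and $Y_{j+1}^n$. Glue the result to the existing variables along $(e_{j+1},Y_{j+1})$. This produces $e_0^j\prec e_j\prec e_{j+1}$, where $(e_0^j,Y_0^j)$ has the law of $(e_0,Y_0)$, and
$$(e_j)_*(Y_j^n\,\mathbb P)\le\alpha\m,\qquad Y_j=\sigma_0Y_0^j+\sigma_2Y_{j+1}.$$
All these events have the same speed $\ell$. Solving the recursion gives
$$Y_j=\sigma_0\bar Y_j+\sigma_2Y_L ,$$
where from now on the coefficients belong to $k\ell^2$ and $(t_0,t_j,t_L)$. Here $\bar Y_j$ is a convex combination of $Y_0^j,\dots,Y_0^{L-1}$ whose weights depend only on $\ell$. To see that the weights sum to one, note that for equal $Y_0^i$ all the $Y_j$ lie on one solution of $Y''+k\ell^2Y=0$.

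Attach to $(e_0^1,Y_0^1)$ an initial point according to the original law of $(x,e_0,Y_0)$. Joining this point, $e_0^1$, $e_1,\dots,e_L$ and $y$ measurably by geodesics gives a random calibrated geodesic $\gamma$. Each $(\ell,(Y_0^i)^n)$ has the law of $(\ell,c/\rho_0(\gamma_0))$.

Let $h=(t_j-t_*)/(t_L-t_*)$ and $J_j=(1-h+h/\alpha(e_L))\,Y_j^n$. The order of the construction ensures $e_j\prec e_L$. So \eqref{lin} gives $J_j\le Y_j^n/\alpha(e_j)$, and hence
\begin{equation}\label{J}
(\gamma_{t_j})_*(J_j\,\mathbb P)\le\m .
\end{equation}
By \eqref{holder} with $c_0=1-h$ and $c_2=h/\alpha(e_L)$, the inequality
$$J_j^{1/N'}\ge\tau_0\,\bar Y_j^{n/N'}+\tau_2\Big(\frac c{\rho_1(\gamma_1)}\Big)^{1/N'},\quad\tau_0=(1-h)\Big(\frac{\sigma_0}{1-h}\Big)^{\frac n{N'}},\quad\tau_2=h\Big(\frac{\sigma_2}h\Big)^{\frac n{N'}}$$
holds for $N'=N$. By monotonicity of power means it holds for all $N'\ge N$. For $\Theta>0$, the function $Y\mapsto(\tau_0Y^{n/N'})\wedge\Theta$ is concave. Therefore
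\begin{equation}\label{trunc}
\E\big[J_j^{1/N'}\wedge2\Theta\big]\ge\E\Big[\tau_0\Big(\frac c{\rho_0(\gamma_0)}\Big)^{1/N'}\!\wedge\Theta\Big]+\E\Big[\tau_2\Big(\frac c{\rho_1(\gamma_1)}\Big)^{1/N'}\!\wedge\Theta\Big].
\end{equation}

\emph{Step 4: the limit.} Take a sequence of such constructions with $q\to\bar q$ in total variation, $t_*\to0$, $t_L\to1$, $c\to1$ and mesh tending to zero. Since $\M$ is proper, the laws of $\gamma$ are tight. Let $\nu$ be a limit point. Its endpoint coupling has marginals $\rho_0\m$, $\rho_1\m$ and costs no more than $\bar q$, so it is optimal.

Fix $t\in(0,1)$ and choose grid times $t_j\to t$. Along a further subsequence, $(\gamma,\rho_0(\gamma_0),\rho_1(\gamma_1),J_j)$ converges in law, with the last three entries in $[0,\infty]$. The endpoint laws converge in total variation, so the limit has the form $(\gamma,\rho_0(\gamma_0),\rho_1(\gamma_1),J)$ with $\gamma$ distributed according to $\nu$.

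The coefficient $\tau_2$ is jointly continuous in $\ell$ and the times, with values in $(0,\infty]$. Its limit is $t\,(\tau^{(t)}_{K,N}(\ell)/t)^{N/N'}$, which is at least $\tau^{(t)}_{K,N'}(\ell)$ by \cite[II, Lemma 1.2]{St}. The same holds for $\tau_0$ with $1-t$ in place of $t$. By lower semicontinuity, \eqref{J} and \eqref{trunc} pass to the limit.

Dividing \eqref{trunc} by $\Theta$ and letting $\Theta\to0$ shows that $J>0$ almost surely. By \eqref{J}, $\gamma_t$ then has a density $\rho_t$, and $\E[J\,|\,\gamma_t]\le1/\rho_t(\gamma_t)$. Hence $\int\rho_t^{1-1/N'}d\m\ge\E[J^{1/N'}]$. Letting $\Theta\to\infty$ gives \eqref{cd}. The measure $\nu$ depends neither on $t$ nor on $N'$, so the proof is complete.
\end{proof}

Theorems \ref{toray} and \ref{tocd} prove Theorem \ref{reduced} for $N\ge2$.

\section{Cones over Metric Measure Spaces}\label{cones}

In this section $\kappa\in\R$, $N\ge1$, $n=N-1$ and $f=\sn_\kappa$. Let $H$ be a closed half of the simply connected surface of curvature $\kappa$. We use polar coordinates $(\theta,r)$, $0\le\theta\le\pi$, about a boundary point, so that the metric is $dr^2+f(r)^2d\theta^2$.

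\begin{definition}[\cite{BS14}]\label{defcone}
The \emph{$(\kappa,N)$-cone} $(\bM,\od,\om)$ over $(\M,\dd,\m)$ is given by the following data.
\begin{itemize}
\item[$\diamond$] $\bM$ is $\M\times[0,\infty)$ if $\kappa\le0$ and $\M\times[0,D_\kappa]$ if $\kappa>0$. Each slice on which $f$ vanishes is collapsed to a point, called a \emph{pole}.
\item[$\diamond$] $\od((x,r),(y,r'))$ is the distance in $H$ between $(0,r)$ and $(\dd(x,y)\wedge\pi,r')$.
\item[$\diamond$] $d\om(x,r)=d\m(x)\otimes f(r)^Ndr$.
\end{itemize}
\end{definition}

We recall the geodesics of a cone \cite[Ch.~I.5]{BH}. A unit speed geodesic $c$ of length at most $\pi$ in $\M$ gives an isometric embedding $(\theta,r)\mapsto(c(\theta),r)$ of a sector of $H$. Every geodesic of $\bM$ that is shorter than $D_\kappa$ and avoids the poles lies in such a sector, of angle less than $\pi$. A geodesic through a pole is radial on both sides, over two points at distance at least $\pi$. For fixed radii in $(0,D_\kappa)$, the distance $\od$ increases strictly with $\dd\in[0,\pi]$.

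Let $P(r)=\int_0^rf$. Along a unit speed geodesic of the model surface, $v=P(r)$ solves $v''+\kappa v=1$, and the angular momentum $j=f(r)^2\dot\theta$ is constant. Moreover, $f(r)\sin(\theta-\theta_*)$ solves $y''+\kappa y=0$ for each constant $\theta_*$. Let $(\theta_i,r_i)$ be three points on a non-radial geodesic, with $\theta$ increasing and with arc length parameters $\bt$, $t_2-t_0<D_\kappa$. Taking $\theta_*=\theta_0$ and $\theta_*=\theta_2$ gives, for every exponent $l>0$,
\begin{equation}\label{sines}
f(r_1)^l\,w^{1,l}_{(\theta_0,\theta_1,\theta_2)}\Big(\frac a{f(r_0)^l},\frac b{f(r_2)^l}\Big)=w^{\kappa,l}_\bt(a,b).
\end{equation}
We also use polar coordinates $(\psi,\varrho)$ about a second boundary point $o=(0,r_*)$, $0<r_*<D_\kappa$. In the interior of $H$ we have $\partial\theta/\partial\varrho>0$ and $f(r)\sin\theta=f(\varrho)\sin\psi$. Consequently
\begin{equation}\label{polar}
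\omega:=f(r)^N\sin^n\theta\,d\theta\,dr=f(\varrho)^N\sin^n\psi\,d\psi\,d\varrho .
\end{equation}

The proof of Theorem \ref{main} has two parts. We first transfer the Bishop--Gromov property between $\M$ and $\bM$, and then the ray condition.

\begin{lemma}\label{bgcone}
\begin{itemize}
\item[(i)] If $\M$ satisfies $\BG(1,n)$, then $\bM$ satisfies $\BG(\kappa,N)$.
\item[(ii)] If $\bM$ satisfies $\CD(\kappa N,N+1)$, then $\M$ satisfies $\BG(1,n)$. In particular, $\diam(\M)\le\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The cone is proper and geodesic, and its diameter is at most $D_\kappa$. Let $S\subset\bM$ be compact and star-shaped, with sections $S_r\subset\M$. If the center is a pole, then the sections shrink as the distance from it grows, and the claim follows.

Otherwise let the center be $(y,r_*)$. The map $\Phi(x,r)=(\dd(y,x),r)$ pushes $\om|_S$ to $G\omega$, where $G(\theta,r)=\m_\theta(S_r)/\sin^n\theta$. The distance from the center is $\varrho\circ\Phi$. Let $(\theta,r)$ lie on the segment from $o$ to $(\theta',r')$, and put $A=S_{r'}\cap\{\dd(y,\cdot)=\theta'\}$. Then $S_r$ contains $\widehat A\cap\{\dd(y,\cdot)=\theta\}$. By Lemma \ref{bg}(ii), for each $\psi$ the function $G$ is nonincreasing in $\varrho$ outside a null set. Integrate over $\psi$ using \eqref{polar}.

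(ii) The cone is proper and geodesic. Hence $\M$ is compact, and points at distance less than $\pi$ are joined by geodesics. Let $F=\{\dd(y,\cdot)\ge\pi\}$, and let $r$ be small. The midpoints between $(y,r)$ and $F\times[r,r+\epsilon]$ lie within distance $\epsilon$ of the pole. So \eqref{mcp} on the cone gives $\epsilon\,\m(F)=O(\epsilon^{N+1})$, and $\m(F)=0$. Since $\m$ has full support, $F$ has empty interior. It follows that $\diam(\M)\le\pi$ and, by compactness, that $\M$ is geodesic.

Let $S\subset\M$ be compact and star-shaped about $y$. Regard $G=\dd(y,\cdot)_*(\m|_S)/\sin^n$ as a distribution on $(0,\pi)$. Take a compact interval $I\subset(0,\pi)$ and $R<D_\kappa$. The points $(x,r)$ with $x\in S$ and $\Phi(x,r)\in\{\psi\in I,\ 0\le\varrho\le R\}$ form a compact set that is star-shaped about $(y,r_*)$. The cone satisfies $\BG(\kappa,N)$, so $\int_IG(\theta(\psi,\varrho))\sin^n\psi\,d\psi$ is nonincreasing in $\varrho$. As $I$ is arbitrary and $\partial\theta/\partial\varrho>0$, we get $G'\le0$. Thus $G$ is a nonincreasing function. Finally, $\m(\{y\})=0$, because $y$ lies on a sphere of radius in $(0,\pi)$ about another point.
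\end{proof}

\begin{theorem}\label{up}
Let $N\ge2$. If $\M$ satisfies $\BG(1,n)$ and $\Ray(1,n)$, then $\bM$ satisfies $\Ray(\kappa,N)$.
\end{theorem}

\begin{proof}
The cone is a Bishop--Gromov space by Lemma \ref{bgcone}(i). Let $U$ be $1$-Lipschitz on $\bM$, with level measures $\om_t$. We parametrize rays by the value of $U$.

\emph{Step 1: radial rays.} Let $e=(x,r)$ be an inner point other than a pole, and let $e_-\prec e\prec e_+$ with both distances less than $D_\kappa$. Then
\begin{equation}\label{squeeze}
U(e_+)-\od((x,\cdot),e_+)\le U(x,\cdot)\le U(e_-)+\od(e_-,(x,\cdot)),
\end{equation}
with equality at $r$, and both bounds are smooth near $r$. Hence $p=\partial_rU(e)$ exists and equals the radial velocity at $e$ of every ray through $e$. Also, Lemma \ref{tools}(ii) applies to $U(x,\cdot)$. Call $e$ \emph{radial} if $|p|=1$. A ray through a non-radial inner point never meets a pole, and all its inner points are non-radial.

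Suppose that a pole is an inner point. Then all non-polar points preceding it lie over the antipodes of one point of $\M$, and the same is true of all non-polar points following it. These sets are $\om$-null by $\BG(1,n)$. So, for almost every $\bt$, the plans of $\mathcal R_U(\bt)$ give no mass to pairs joined by a ray through a pole. The other linked pairs are radial or non-radial. The two kinds have disjoint sets of middle points, so we may treat them separately.

On the radial points, the area formula gives
$$\om_t=\int\sum_{r:\,U(x,r)=t}f(r)^N\delta_{(x,r)}\,d\m(x),$$
where the sum runs over radial inner points. A radial chain of $\mathcal R_U(\bt)$ that does not cross a pole lies over a single $x$, and any one of its three points determines it. Its radii satisfy $f(r_1)^N=w^{\kappa,N}_\bt(f(r_0)^N,f(r_2)^N)$. After disintegration over $x$, a plan with constant marks gives such a chain a mass $g$ with $ag\le f(r_0)^N$ and $bg\le f(r_2)^N$. Hence $g\,w^{\kappa,N}_\bt(a,b)\le f(r_1)^N$. Summing and integrating proves the required inequality for the radial part.

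\emph{Step 2: slicing.} For a non-radial inner point $e=(x,r)$, put $T(e)=U(e)$. Let $\Lambda(e)$ be the solution $v$ of $v''+\kappa v=1$ with $v(T)=P(r)$ and $v'(T)=f(r)p$, viewed as a point of $\R^2$. It is preserved by $\prec$. It determines the radius $r(t)$ along a complete non-radial model geodesic, and the angular momentum $j=f(r)\sqrt{1-p^2}>0$.

Fix $t_*\in\mathbb Q$. Let $W$ be the $\sigma$-compact set of non-radial inner points that lie on a common ray with an inner point of level $t_*$. Put
$$Q=v(t_*),\qquad R=r(t_*)=P^{-1}(Q),\qquad\theta(\Lambda,t)=\int_{t_*}^t\frac j{f(r(s))^2}\,ds .$$
Almost everywhere on $W$, define
$$\beta=\frac{\partial_r^2U}{1-p^2},\qquad\alpha=\cs_\kappa(t_*-T)+\sn_\kappa(t_*-T)\,\beta .$$
Radial lines are geodesics. So \eqref{squeeze} and the formula for the Hessian of the distance in the model surface give
\begin{equation}\label{beta}
-\ct_\kappa(\od(e,e_+))\le\beta(e)\le\ct_\kappa(\od(e_-,e)).
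\end{equation}
Choosing $e_-$ or $e_+$ slightly beyond the level $t_*$ shows that $\alpha>0$.

We apply Lemma \ref{slice} with $k=1$ and $\mathsf n_t=jf(r)^{-n}\alpha\,\om_t$. In $\mathcal W$, the chains between compact sets form a compact set that avoids the poles, and \eqref{beta} bounds $\alpha$ at their middle points. So $\mathcal W$ is proper. Let $u_Q$ be the distance in $\M$ from $\{U(\cdot,R)=t_*\}$, with the sign of $U(\cdot,R)-t_*$.

Let $e=(x,r)\in W$ with $T(e)>t_*$, and let $(z,R)\prec e$ be an event of level $t_*$. Then $\dd(z,x)=\theta(\Lambda,T)\in(0,\pi)$. If $U(z',R)\le t_*$, then
$$\od((z',R),e)\ge T(e)-t_*=\od((z,R),e),$$
and so $\dd(z',x)\ge\dd(z,x)$. Hence $u_Q(x)=\theta(\Lambda,T)$. The case $T(e)<t_*$ is symmetric. Thus rays of $U$ in $W$ project to rays of $u_Q$, which proves (a) and the ``if'' part of (b).

Conversely, let $x_0\prec z\prec x_2$ as in (b). A ray from $x_0$ through $z$ to $x_2$ contains a point $z_*$ with $U(z_*,R)=t_*$ and $\dd(x_i,z_*)=|u_Q(x_i)|$. Distances in the cone depend only on the radii and on the distance in $\M$. Hence $e_0\prec(z_*,R)\prec e_2$. Lifting the two pieces to geodesics of their sectors gives a ray of $U$ from $e_0$ to $e_2$ that passes over $z$. This proves (b).

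For (c), let $e=(x,r)$ and $e'=(x,r')$ have the same $Q$. If $u_Q(x)=0$, then $r=R=r'$. If, say, $u_Q(x)>0$, take events $(z,R)\prec e$ and $(z',R)\prec e'$ of level $t_*$. Since $\dd(z,x)=\dd(z',x)$, we also have $(z,R)\prec e'$. So $\Lambda(e)=\Lambda(e')$. By (a), $T(e)=T(e')$, and hence $r=r'$. Next, with $\delta=t_*-U(x,r)$,
$$Q=P(r)\cs_\kappa\delta+f(r)\,p\,\sn_\kappa\delta+P(\delta).$$
Differentiating in $r$ at fixed $x$ and using $f'=1-\kappa P$ gives
$$\partial_rQ=f(r)(1-p^2)\cs_\kappa\delta+f(r)\,\partial_r^2U\,\sn_\kappa\delta=\frac{j^2\alpha}{f(r)} .$$
By the area formula, $\m\otimes dQ$ pulls back to $j^2\alpha f^{-N-1}\om=\dot\theta\cdot jf^{-n}\alpha\,\om$. This proves (c).

Now Lemma \ref{slice} applies. We remove the labels $j$ and $f(r(t_i))^{-n}$ from the measures by Lemma \ref{fibers}(i) and \eqref{sines}. For almost every $\bt$ and all rational $t_*\in(t_0,t_2)$,
\begin{equation}\label{slcone}
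\text{the layers $W_{t_i}$ with the measures $\alpha\,\om_{t_i}$ satisfy }\BM(w^{\kappa,n}_\bt).
\end{equation}

\emph{Step 3: the extra dimension.} Fix such a $\bt$ for which $\beta$ is defined almost everywhere on the non-radial parts of the three layers. Let $q$ be a plan with constant marks $a,b$ on a compact product $A\times B$ of non-radial inner points. All chains from $A$ to $B$ lie in $W$, for every $t_*\in(t_0,t_2)$. Applying \eqref{slcone} with the marks $\alpha(e_0)a$ and $\alpha(e_2)b$ gives
$$\int_{Z(A,B)}\alpha\,d\om_{t_1}\ge\int w^{\kappa,n}_\bt\big(\alpha(e_0)a,\alpha(e_2)b\big)\,dq .$$
Let $t_*\to t_1$. By \eqref{beta}, $\alpha\to1$ uniformly on $Z(A,B)$. Put $d=t_2-t_0$ and
$$\lambda_0=\cs_\kappa d+\beta(e_0)\sn_\kappa d,\qquad\lambda_2=\cs_\kappa d-\beta(e_2)\sn_\kappa d .$$
As a function of $t_*$, $\alpha$ solves $y''+\kappa y=0$. Its limits at $e_0$ and $e_2$ are therefore $\alpha_0=\sigma_0+\sigma_2\lambda_0$ and $\alpha_2=\sigma_0\lambda_2+\sigma_2$, where the coefficients belong to $\kappa$ and $\bt$. By Fatou's lemma,
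$$\om_{t_1}(Z(A,B))\ge\int w^{\kappa,n}_\bt(\alpha_0a,\alpha_2b)\,dq .$$

Move the points $e_0\prec e_2$ radially and expand the inequality $U(e_2)-U(e_0)\le\od(e_0,e_2)$ to second order. Let $\epsilon_0,\epsilon_2$ be the components of the two displacements normal to the connecting model geodesic. They can be prescribed arbitrarily, since $|p|<1$. The second variation formula gives
$$\beta(e_2)\epsilon_2^2-\beta(e_0)\epsilon_0^2\le\frac{(\epsilon_0^2+\epsilon_2^2)\cs_\kappa d-2\epsilon_0\epsilon_2}{\sn_\kappa d}.$$
So the form $\lambda_0\epsilon_0^2-2\epsilon_0\epsilon_2+\lambda_2\epsilon_2^2$ is nonnegative, which means $\lambda_0>0$ and $\lambda_0\lambda_2\ge1$. Hence $\alpha_2\ge\alpha_0/\lambda_0$, and
$$\frac{\sigma_0}{\alpha_0}+\frac{\sigma_2}{\alpha_2}\le\frac{\sigma_0+\sigma_2\lambda_0}{\alpha_0}=1 .$$
Now \eqref{holder} with $c_i=\sigma_i/\alpha_i$ yields $w^{\kappa,n}_\bt(\alpha_0a,\alpha_2b)\ge w^{\kappa,N}_\bt(a,b)$. This is the required inequality for the non-radial part.
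\end{proof}

\begin{theorem}\label{down}
Let $N\ge1$. If $\bM$ satisfies $\CD(\kappa N,N+1)$, then $\M$ satisfies $\Ray(1,n)$.
\end{theorem}

\begin{proof}
By Lemma \ref{bgcone}(ii), $\M$ is a Bishop--Gromov space of diameter at most $\pi$. By Theorem \ref{toray}, $\bM$ satisfies $\Ray(\kappa,N)$.

Let $u$ be $1$-Lipschitz on $\M$, with level measures $\m_s$, and let $s_*\in\mathbb Q$. Let $\theta(x)$ be $u(x)-s_*$, truncated to $[0,\pi]$. The map $\Phi(x,r)=(\theta(x),r)$ from $\bM$ to $H$ is $1$-Lipschitz, and so is $U=\varrho\circ\Phi$.

Let $X$ be the set of non-polar points $(x,r)$ with $x\in I_u$ and $0<\theta(x)<\pi$. For $(x,r)\in X$ and $(x',r')$ with $\Phi(x',r')$ in the interior of $H$, we have $(x,r)\prec(x',r')$ for $U$ exactly when the two images have the same $\psi$ and $x\prec x'$ for $u$. Hence $X\subset I_U$, the set $X$ contains the middle point of every chain with ends in $X$, and $\psi\circ\Phi$ is a label. In particular, for almost every triple $\boldsymbol\varrho$ the restriction of $\mathcal R_U(\boldsymbol\varrho)$ to $X$ is a proper network that satisfies $\BM(w^{\kappa,N}_{\boldsymbol\varrho})$.

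We have $\om|_X=\int(\m_{s_*+\theta}\otimes\delta_r)\sin^{-n}\theta\,d\omega$. Let $(\theta_i,r_i)$ be the point with coordinates $(\psi,\varrho_i)$, and let $s_i=s_*+\theta_i$. By \eqref{polar}, the fiber over $\psi$ is the network $\mathcal R_u(\bs)$ with the measures
$$\frac{f(\varrho_i)^N\sin^n\psi}{\sin^n\theta_i}\,\m_{s_i}=\frac{f(r_i)^N\sin\theta_i}{\sin\psi}\,\m_{s_i}.$$
By Lemma \ref{fibers} and \eqref{sines}, the measures $\sin\theta_i\,\m_{s_i}$ satisfy $\BM(w^{1,N}_\bs)$ for almost every $(\psi,\boldsymbol\varrho)$.

For fixed $\psi$, the map $\varrho\mapsto\theta$ is a diffeomorphism onto an interval. These intervals exhaust $(0,\pi)$ as $\psi$ approaches the direction of the point $r=0$. So for almost every $\bs$, all rational $s_*\in(s_2-\pi,s_0)$ and all plans $q$ of $\mathcal R_u(\bs)$ on $A\times B$ with constant marks,
$$\m_{s_1}(Z(A,B))\ge|q|\,\frac{w^{1,N}_\bs(a\sin\theta_0,\,b\sin\theta_2)}{\sigma_0\sin\theta_0+\sigma_2\sin\theta_2}.$$
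As $s_*$ varies, the ratios $\sin\theta_2/\sin\theta_0$ are dense in $(0,\infty)$. By the equality case of \eqref{holder} with $c_i=\sigma_i\sin\theta_i$, the supremum of the right-hand side is $|q|\,w^{1,n}_\bs(a,b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $N\ge2$]
$(i)\Rightarrow(ii)$: By Lemma \ref{bg}(i) and Theorem \ref{toray}, $\M$ satisfies $\BG(1,n)$ and $\Ray(1,n)$. Theorem \ref{up} gives $\Ray(\kappa,N)$ for the cone, and Theorem \ref{tocd} gives $\CD(\kappa N,N+1)$.

$(ii)\Rightarrow(i)$: By Theorem \ref{down}, $\M$ satisfies $\Ray(1,n)$, which includes the diameter bound. Theorem \ref{tocd} gives $\CD(N-1,N)$.
\end{proof}

\subsection*{Extension to $N<2$}

For $n<1$ the weights $w^{k,n}_\bs$ are not concave, so Lemma \ref{marks} is not available. In this range, known structure theorems show that the space is one-dimensional.

\begin{lemma}\label{oned}
A $\CD(K,2)$ space of Hausdorff dimension less than $2$ is isometric to a circle or to a closed, possibly unbounded, interval.
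\end{lemma}

\begin{proof}
The space is locally doubling \cite{St} and supports a local Poincar\'e inequality \cite{R12}. By Cheeger's theorem \cite{Ch} it has a measurable differentiable structure, and the minimal weak upper gradient of a function is a pointwise norm of its differential. The various notions of weak gradient agree \cite{AGS}. A chart with values in $\R^d$ pushes $\m$ to an absolutely continuous measure \cite{DMR}, so $d$ is at most the Hausdorff dimension. Thus $d\le1$. Every norm on $\R$ is Euclidean, so the space is infinitesimally Hilbertian and satisfies $\mathsf{RCD}^*(K,2)$.

Up to a null set, $\m$ is absolutely continuous with respect to $\mathcal H^d$ on the set of points with tangent space $\R^d$ \cite{MN,KM}. These sets are therefore null for $d\ge2$. By \cite[Theorem 1.1]{KL}, an $\mathsf{RCD}^*$ space with this property is a circle or an interval.
\end{proof}

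On such a space, Lemma \ref{bg}(iv) shows that $\m$ has a density $g$ with respect to length. The condition $\Ray(k,n)$, applied to arc length coordinates, gives $g(s_1)\ge w^{k,n}_\bs(g(s_0),g(s_2))$ for almost every triple along any geodesic. Hence
\begin{equation}\label{dens}
g=Y^n\text{ with }Y''+kY\le0\quad\text{if }n>0,\qquad g\text{ is constant}\quad\text{if }n=0,
\end{equation}
the differential inequality being understood in the sense of distributions. We also use \cite[II, Theorem 1.7]{St}: on a convex subset of a $d$-dimensional Riemannian manifold with $\mathsf{Ric}\ge K$, the measure $Y^n\,d\mathsf{vol}$ satisfies $\CD(K+kn,d+n)$ whenever $Y''+kY\le0$ along unit speed geodesics.

\begin{proof}[Proof of Theorem \ref{reduced} for $1<N<2$]
The condition $\CD^*(K,N)$ implies $\CD^*(K,2)$, and hence $\CD(K,2)$ by the case already proved. The Hausdorff dimension is at most $N$, so Lemma \ref{oned} applies. Theorem \ref{toray} gives \eqref{dens} with $k=K/n$, and this implies $\CD(K,N)$.
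\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $1\le N<2$]
Each of (i) and (ii) implies $\BG(1,n)$ and $\Ray(1,n)$ for $\M$. Under (ii), use Lemma \ref{bgcone}(ii) and Theorem \ref{down}. Under (i), use Lemma \ref{bg}(i) and Theorem \ref{toray}; if $N=1$, apply the latter to $\CD(0,n'+1)$ and let $n'\downarrow0$.

Since $w^{1,n}_\bs\ge w^{0,1}_\bs$, the space satisfies $\Ray(0,1)$, and hence $\CD(0,2)$ by Theorem \ref{tocd}. By $\BG(1,n)$, balls of radius $r\le\pi$ have measure at least $cr^N$, so the Hausdorff dimension is at most $N$. By Lemma \ref{oned}, $\M$ is a circle or an interval of diameter at most $\pi$, and \eqref{dens} holds with $k=1$.

It remains to see that every such space satisfies both (i) and (ii). Assertion (i) follows from the result just quoted. If $\M$ is an interval, the cone is a convex sector of $H$ with density $(f(r)Y(\theta))^n$ with respect to area, or with constant density if $n=0$. By \eqref{sines} with $l=1$, the function $y=f(r)Y(\theta)$ satisfies $y''+\kappa y\le0$ along geodesics. So the cone satisfies $\CD(\kappa+\kappa n,2+n)=\CD(\kappa N,N+1)$. If $\M$ is a circle, integrating $Y''+Y\le0$ rules out $n>0$. Then $N=1$ and the density is constant, and (ii) is a case of \cite[Theorem 3.10]{BS14}.
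\end{proof}

\end{document}
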